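\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{Assumption}[lemma]{Assumption}

\newcommand{\X}{\mathbb{X}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\title{Markov Martingales with Given Marginals in Arbitrary Dimension and Semi-Uniform Feller Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
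\maketitle

\begin{abstract}
This paper studies Markov processes with prescribed marginal distributions. It proves that every family of probability measures on $\R^d,$ or on a separable Banach space, that increases in the convex order is the family of marginals of a martingale that is Markov in its natural filtration. This extends Kellerer's theorem of 1972 from the real line to all dimensions, without regularity assumptions and without changing the marginals. The proof shows that a closed set of laws with fixed marginals contains a Markov law if it is stable under concatenation and equicontinuous in probability. Kellerer's Lipschitz kernels are replaced by continuity of transition operators at generic points of a minimal stable set. The same selection theorem gives Markov versions of the superposition principle for Fokker--Planck--Kolmogorov equations and of the representation of absolutely continuous curves in Wasserstein spaces.
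\end{abstract}

\section{Introduction}\label{sec:intro}

Many models specify the distribution of a process at each time and say nothing about its joint distributions. This happens when the data are option prices, a solution of a Fokker--Planck--Kolmogorov equation, or a curve of measures in optimal transport. The marginals of a martingale increase in the convex order, and families of measures with this property are called peacocks \cite{HPRY}. Strassen \cite{St} proved that every sequence of measures on $\R^d$ increasing in the convex order is the sequence of marginals of a martingale. That martingale can be built one step at a time, so it can be chosen Markov. In continuous time the Markov property is much harder to obtain. Kellerer \cite{Ke} proved in 1972 that every peacock on the real line is the family of marginals of a Markov martingale. Other proofs and refinements are given in \cite{BHS,Lo}.

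This paper answers the question whether Kellerer's theorem holds in $\R^d$ for $d\ge2;$ see the discussions of this problem in \cite{BJ,HR,Ju,PRS}. Doob \cite{Do}, for compact state spaces, and Hirsch and Roynette \cite{HR}, for $\R^d,$ constructed martingales with given marginals but without the Markov property. The one-dimensional proofs use martingale kernels that are Lipschitz in the starting point, and such kernels may not exist if $d\ge2;$ see Juillet \cite{Ju}. The closest earlier result known to us is due to Pammer, Robinson, and Schachermayer \cite{PRS}. They construct a strongly Markov martingale diffusion in every dimension after the marginals have been convolved with nondegenerate Gaussian measures.

Two forms of the Markov property must be distinguished. In the statement of Kellerer's theorem, and in this paper, the past at time $t$ is $\sigma(X_s:s\le t).$ A stronger property is obtained if the filtration is first made right-continuous. The counterexamples in \cite{PRS} concern this stronger property, which fails there because the germ $\sigma$-field at the initial time is not trivial. Example~\ref{ex:germ} recalls this obstruction.

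Theorem~\ref{th:Kellerer} states that \emph{every} peacock on $\R^d,$ and more generally on a separable Banach space, indexed by an arbitrary totally ordered set, is the family of marginals of a Markov martingale. It follows from the selection result in Theorem~\ref{th:selection}, which has two further consequences. First, the process in the superposition principle of Figalli \cite{Fi} and Trevisan \cite{Tr} can be chosen Markov without ellipticity, continuity, or uniqueness assumptions. The same is then true for the mimicking process of Gy\"ongy \cite{Gy} and Brunick and Shreve \cite{BS}. For such coefficients the Markov property was known under uniqueness or extremality conditions on the marginals; see \cite{RR}. Krylov's selection theorem \cite{Kr} does not preserve a prescribed family of marginals. Second, Lisini's optimal representation \cite{Li} of an absolutely continuous curve in a Wasserstein space can be chosen Markov. Boubel and Juillet \cite{BJ,BJ2} obtained such a representation on the real line.

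The difficulty is that conditioning is not continuous under weak convergence. A process can be made Markov at finitely many times without changing its marginals, but the property may be lost in the limit. Feinberg, Kasyanov, and Zgurovsky \cite{FKZ} met the same discontinuity in control with incomplete information. They showed that posterior distributions converge when joint distributions converge semi-uniformly, that is, weakly in the unobserved variable and uniformly over Borel sets in the observed one. The continuity of transition operators used below corresponds to this convergence, with the present state as the observation and a future state as the unobserved variable. In \cite{FKZ} semi-uniform Feller continuity is an assumption on the model. No such assumption is available here. However, when the marginals are fixed, this continuity holds automatically at a generic point of a compact set of laws. It remains to find a compact set in which almost Markov laws are dense. We show that a minimal set stable under concatenation has this property, with an error that is uniform in time.

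Several other ingredients are classical. Concatenation of laws with matching marginals is used in \cite{Ke}, and laws made Markov at finitely many times are studied in \cite{BJ}. Minimal compact sets for an operation that is not jointly continuous appear in the Ellis--Numakura lemma \cite{El}. The use of minimality together with the comparison of weak and norm topologies goes back to Namioka and Asplund \cite{NA} and Namioka \cite{Na}.

Section~\ref{sec:model} describes laws with given marginals and their concatenations. Section~\ref{sec:reduction} reduces an arbitrary peacock to one with a convenient time parameter. Section~\ref{sec:SUF} proves that semi-uniform Feller continuity is generic. Section~\ref{sec:selection} presents the selection theorem, and Section~\ref{sec:appl} applies it to martingales, diffusions, and curves of measures. The longer proofs are in Appendix~\ref{app}.

\section{Model Description}\label{sec:model}

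Let $\X$ be a Borel subset of a Polish space, with a metric $\rho\le1.$ We fix a countable family $\HH$ of bounded continuous functions on $\X$ that determines weak convergence of probability measures; see Parthasarathy \cite[Theorem~II.6.6]{Pa}. In particular, $\HH$ separates probability measures.

Let $\T$ be a nonempty totally ordered set. A \emph{law} is a probability measure on $\X^\T$ with the product $\sigma$-field. We denote the coordinates by $X_t$ and set
\[
\F_t:=\sigma(X_r:r\le t),\qquad \F^t:=\sigma(X_r:r\ge t),\qquad \F_{s,t}:=\sigma(X_r:s\le r\le t).
\]
For a family $\mu=(\mu_t)_{t\in\T}$ of probability measures on $\X,$ let $\Pi(\mu)$ be the set of laws under which $X_t$ has distribution $\mu_t$ for every $t.$ It carries the topology of weak convergence of finite-dimensional distributions. A \emph{product variable} is a function $\xi=\prod_{i=1}^nf_i(X_{t_i})$ with bounded Borel functions $f_i.$

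The norm of $L^2(\mu_t)$ is denoted by $\|\cdot\|_t.$ For $P\in\Pi(\mu),$ $t\le u,$ and a bounded Borel function $h,$ let $T^P_{t,u}h$ be a bounded Borel function such that
\[
T^P_{t,u}h(X_t)=\E_P[h(X_u)\,|\,X_t]\qquad P\mbox{-a.s.}
\]
It is unique up to $\mu_t$-null sets, and $\|T^P_{t,u}h\|_t\le\|h\|_u.$

\begin{definition}\label{def:Markov}
A law $P\in\Pi(\mu)$ is Markov if $\E_P[h(X_u)\,|\,\F_t]=T^P_{t,u}h(X_t)$ $P$-a.s.\ for all $t\le u$ in $\T$ and all bounded Borel functions $h.$
\end{definition}

Equivalently, $\F_t$ and $\F^t$ are conditionally independent given $X_t$ for every $t\in\T.$

For $P,Q\in\Pi(\mu)$ and $\tau\in\T,$ the \emph{concatenation} $R=P\otimes_\tau Q\in\Pi(\mu)$ is defined by
\begin{equation}\label{eq:concat}
\E_R[\xi\eta]=\int_\X\E_P[\xi\,|\,X_\tau=x]\;\E_Q[\eta\,|\,X_\tau=x]\,\mu_\tau(dx)
\end{equation}
for bounded $\F_\tau$-measurable $\xi$ and bounded $\F^\tau$-measurable $\eta.$ It exists by disintegration of finite-dimensional distributions and Kolmogorov's extension theorem. The law $R$ agrees with $P$ on $\F_\tau$ and with $Q$ on $\F^\tau.$ For $t\ge\tau$ and every $Q$-integrable $\F^\tau$-measurable $\eta,$
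\begin{equation}\label{eq:future}
\E_R[\eta\,|\,\F_t]=\E_Q[\eta\,|\,\F_{\tau,t}]\qquad R\mbox{-a.s.}
\end{equation}
Indeed, by \eqref{eq:concat}, the two sides have the same integral against $\xi\zeta$ whenever $\xi$ is bounded and $\F_\tau$-measurable and $\zeta$ is bounded and $\F_{\tau,t}$-measurable.

\begin{lemma}\label{lm:basic}
The following statements hold:
\begin{itemize}
\item[{\rm(i)}] $\Pi(\mu)$ is a compact Hausdorff space, and its topology is the weakest one in which $P\mapsto\E_P\xi$ is continuous for every product variable $\xi;$
\item[{\rm(ii)}] $P\otimes_\tau Q$ is continuous in $P$ for fixed $Q,$ and it is continuous in $Q$ for fixed $P.$
\end{itemize}
\end{lemma}

\begin{proof}
(i) Each $\mu_t$ is tight. Hence the couplings of finitely many marginals form a weakly compact set. By Kolmogorov's theorem, $\Pi(\mu)$ is the set of consistent families in the product of these compact sets, and consistency is a closed condition.

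Let $\xi=\prod_{i=1}^nf_i(X_{t_i})$ with $|f_i|\le1.$ Replacing each $f_i$ by a continuous function $g_i$ with $|g_i|\le1$ changes $\E_P\xi$ by at most $\sum_i\int|f_i-g_i|\,d\mu_{t_i}.$ This bound does not depend on $P$ and can be made arbitrarily small. Thus the functions $P\mapsto\E_P\xi$ are continuous. They separate the points of a compact space, so they generate its topology.

(ii) Write a product variable as $\xi\eta,$ where $\xi$ contains the factors with $t_i\le\tau.$ Then $\E_{P\otimes_\tau Q}[\xi\eta]=\E_P[\xi g(X_\tau)],$ where $g(x):=\E_Q[\eta\,|\,X_\tau=x]$ does not depend on $P.$ This expression is continuous in $P$ by (i). The argument for $Q$ is symmetric.
\end{proof}

\begin{definition}\label{def:stable}
A set $\M\subset\Pi(\mu)$ is stable if it is nonempty and closed, and $P\otimes_\tau Q\in\M$ for all $P,Q\in\M$ and $\tau\in\T.$ A stable set is minimal if it has no proper stable subset.
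\end{definition}

Stable sets are not required to be convex. We use the following assumption on $\T$ and $\M.$

\begin{Assumption}\label{as:cont}
\begin{itemize}
\item[{\rm(i)}] $\T\subset\R,$ and $\T\cap[s,u]$ is compact for all $s\le u$ in $\T;$
\item[{\rm(ii)}] $\M$ is equicontinuous in probability, that is, for each $t\in\T,$
\[
\sup_{P\in\M}\E_P\,\rho(X_s,X_t)\to0\qquad\mbox{as }s\to t,\ s\in\T.
\]
\end{itemize}
\end{Assumption}

Every interval satisfies (i), and (ii) passes to subsets of $\M.$ Under Assumption~\ref{as:cont} we fix a countable dense set $D\subset\T$ containing all points of $\T$ that are not limits of strictly increasing sequences in $\T.$ There are at most countably many such points. A law in $\M$ is determined by its finite-dimensional distributions at times in $D.$ Therefore, a closed set $\M$ satisfying Assumption~\ref{as:cont} is compact and metrizable.

\section{Reduction of Peacocks to Normalized Peacocks}\label{sec:reduction}

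In this section we show that, after a change of time, the martingale laws with given marginals form a stable set satisfying Assumption~\ref{as:cont}. The existence of martingale laws is known in $\R^d$ \cite{HR}, and parametrizing a peacock by the integral of a strictly convex function is a standard device; see, e.g., \cite{BHS}. We include proofs in the generality needed here.

Let $\BB$ be a separable Banach space, for example $\R^d.$ Fix linear functionals $\ell_1,\ell_2,\ldots$ of norm at most one that separate the points of $\BB,$ and set
\[
\rho(x,y):=\sum_{k=1}^\infty2^{-k}\min\{1,|\ell_k(x-y)|\},\qquad
\varphi(x):=\sum_{k=1}^\infty2^{-k}\sqrt{1+\ell_k(x)^2}.
\]
The function $\varphi$ is convex and Lipschitz on $\BB.$ The map $x\mapsto(\ell_k(x))_{k\ge1}$ is a continuous injection of $\BB$ into $\R^\infty.$ By the Lusin--Souslin theorem, $\X:=(\BB,\rho)$ is isometric to a Borel subset of a Polish space and has the same Borel sets as $\BB.$

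\begin{definition}\label{def:peacock}
A family $\mu=(\mu_t)_{t\in\T}$ of probability measures on $\BB$ is a peacock if $\int\|x\|\,\mu_t(dx)<\infty$ for all $t,$ and $t\mapsto\int f\,d\mu_t$ is nondecreasing for every convex Lipschitz function $f$ on $\BB.$ A peacock is normalized if $\T$ satisfies Assumption~\ref{as:cont}(i) and $\int\varphi\,d\mu_t=t$ for all $t\in\T.$
\end{definition}

For a peacock $\mu,$ let ${\rm Mart}(\mu)$ be the set of laws in $\Pi(\mu)$ under which $X$ is an $(\F_t)$-martingale, and let $\theta(t):=\int\varphi\,d\mu_t.$

\begin{lemma}\label{lm:mart}
For every peacock $\mu$ the set ${\rm Mart}(\mu)$ is stable. Moreover, for $P\in{\rm Mart}(\mu)$ and $s\le t,$
\begin{equation}\label{eq:modulus}
\E_P\,\rho(X_s,X_t)\le\big(2(\theta(t)-\theta(s))\big)^{1/4}\,\theta(t)^{3/4}.
\end{equation}
In particular, if $\mu$ is normalized, then ${\rm Mart}(\mu)$ satisfies Assumption~\ref{as:cont}.
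\end{lemma}

\begin{lemma}\label{lm:normalize}
For every peacock $(\mu_t)_{t\in\T}$ there is a normalized peacock $(\nu_z)_{z\in\T'}$ such that $\theta(\T)\subset\T'$ and $\nu_{\theta(t)}=\mu_t$ for all $t\in\T.$
\end{lemma}

The proofs of these two lemmas are in Appendix~\ref{app}.

\section{Semi-Uniform Feller Points and their Properties}\label{sec:SUF}

In this section we recall the semi-uniform Feller property and its relation to posterior distributions. The main result of the section is Theorem~\ref{th:generic}.

\subsection{Semi-Uniform Convergence and Posterior Distributions}

Let $\Sp_1,\Sp_2,$ and $\Sp_3$ be Borel subsets of Polish spaces. The next definition is the pointwise form of \cite[Definition~4.1]{FKZ}.

\begin{definition}\label{def:SUF}
A stochastic kernel $\Psi$ on $\Sp_1\times\Sp_2$ given $\Sp_3$ is semi-uniform Feller at $z\in\Sp_3$ if, for every sequence $z_n\to z$ and every bounded continuous function $f$ on $\Sp_1,$
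\[
\lim_{n\to\infty}\sup_{B}\left|\int_{\Sp_1\times B}f(s_1)\,\Psi(ds_1,ds_2|z_n)-\int_{\Sp_1\times B}f(s_1)\,\Psi(ds_1,ds_2|z)\right|=0,
\]
where the supremum is over all Borel sets $B\subset\Sp_2.$
\end{definition}

The following statement is \cite[Theorem~4.11(a,b)]{FKZ} applied to a parameter space consisting of one convergent sequence, in the case of a constant second marginal.

\begin{theorem}[Feinberg, Kasyanov, and Zgurovsky]\label{th:FKZ}
Suppose that $\Psi(ds_1,ds_2|z)=\Phi(ds_1|s_2,z)\,\nu(ds_2),$ where the probability measure $\nu$ does not depend on $z.$ Then $\Psi$ is semi-uniform Feller at $z$ if and only if every sequence $z_n\to z$ has a subsequence along which $\Phi(\,\cdot\,|s_2,z_n)$ converges weakly to $\Phi(\,\cdot\,|s_2,z)$ for $\nu$-almost all $s_2.$
\end{theorem}

\subsection{Continuity Properties of Transition Operators}

In this subsection $\M\subset\Pi(\mu)$ is a nonempty closed set satisfying Assumption~\ref{as:cont}. For $r\le u$ in $\T,$ let $\Psi_{r,u}(\,\cdot\,|P)$ be the distribution of $(X_u,X_r)$ under $P.$ This is a weakly continuous stochastic kernel on $\X\times\X$ given $\M,$ and its second marginal is always $\mu_r.$ The integral of $h$ with respect to the corresponding posterior distribution is $T^P_{r,u}h.$

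\begin{lemma}\label{lm:lsc}
For each $u\in\T$ and each bounded Borel function $h,$ the function $(P,t)\mapsto\|T^P_{t,u}h\|_t^2$ is lower semi-continuous on $\M\times\{t\in\T:t\le u\}.$
\end{lemma}

\begin{proof}
Bounded Lipschitz functions are dense in $L^2(\mu_t).$ Therefore
\[
\|T^P_{t,u}h\|_t^2=\sup_f\ \E_P\big[2f(X_t)h(X_u)-f(X_t)^2\big],
\]
where $f$ ranges over the bounded Lipschitz functions on $\X.$ For each $f$ the expectation is continuous in $P$ by Lemma~\ref{lm:basic}(i). By Assumption~\ref{as:cont}(ii), it is continuous in $t$ uniformly in $P.$ So it is jointly continuous, and the supremum is lower semi-continuous.
\end{proof}

\begin{theorem}\label{th:generic}
There is a dense $G_\delta$ set $G\subset\M$ such that, for all $P\in G$ and all $r\le u$ in $D,$ the kernel $\Psi_{r,u}$ is semi-uniform Feller at $P.$ In particular, if $P\in G$ and $P_n\to P$ in $\M,$ then
\begin{equation}\label{eq:strong}
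\|T^{P_n}_{r,u}h-T^P_{r,u}h\|_r\to0
\end{equation}
for all $r\le u$ in $D$ and all bounded continuous functions $h.$
\end{theorem}

\begin{proof}
The continuity points of a bounded lower semi-continuous function on a compact metric space form a dense $G_\delta$ set. Let $G$ be the set of common continuity points of the countably many functions $P\mapsto\|T^P_{r,u}h\|_r^2,$ where $r\le u$ are in $D$ and $h\in\HH.$ By Lemma~\ref{lm:lsc} and Baire's theorem, $G$ is a dense $G_\delta$ set.

Let $P\in G,$ $P_n\to P,$ and $h\in\HH.$ For bounded Borel $f,$ Lemma~\ref{lm:basic}(i) gives $\E_{P_n}[f(X_r)h(X_u)]\to\E_P[f(X_r)h(X_u)].$ Hence $T^{P_n}_{r,u}h\to T^P_{r,u}h$ weakly in $L^2(\mu_r).$ The norms also converge, so \eqref{eq:strong} holds for $h\in\HH.$ Along a diagonal subsequence the convergence holds $\mu_r$-a.e.\ for all $h\in\HH$ simultaneously. Thus the posterior distributions converge weakly $\mu_r$-a.e.\ along this subsequence, and $\Psi_{r,u}$ is semi-uniform Feller at $P$ by Theorem~\ref{th:FKZ}. Since the argument applies to every subsequence of $(P_n),$ bounded convergence gives \eqref{eq:strong} for all bounded continuous $h.$
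\end{proof}

\section{Markov Laws in Stable Sets}\label{sec:selection}

The following theorem is the main tool of the paper.

\begin{theorem}[Markov selection with given marginals]\label{th:selection}
Every stable set $\M\subset\Pi(\mu)$ satisfying Assumption~\ref{as:cont} contains a Markov law. Moreover, the minimal stable subsets of $\M$ are exactly the sets $\{P\}$ with $P\in\M$ Markov.
\end{theorem}

\begin{proof}
See Appendix~\ref{app}.
\end{proof}

Theorem~\ref{th:generic} controls only countably many times, and a law that is Markov at a dense set of times need not be Markov. The three lemmas below provide the control that is uniform in time.

A \emph{test} is a pair $(u,h),$ where $u\in\T$ and $h$ is a bounded Borel function on $\X.$ For $t\le u,$ the \emph{defect} of a law $P$ is
\begin{equation}\label{eq:defect}
\begin{aligned}
\Delta_P(t;u,h)&:=\E_P\Big[\big(\E_P[h(X_u)\,|\,\F_t]-T^P_{t,u}h(X_t)\big)^2\Big]\\
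&\phantom{:}=\E_P\Big[\big(\E_P[h(X_u)\,|\,\F_t]\big)^2\Big]-\|T^P_{t,u}h\|_t^2 .
\end{aligned}
\end{equation}
A law is Markov if and only if all its defects vanish. By Jensen's inequality,
\begin{equation}\label{eq:two}
\|T^P_{r,u}h\|_r^2-\|T^P_{t,u}h\|_t^2\le\Delta_P(t;u,h)\le\|h\|_u^2-\|T^P_{t,u}h\|_t^2,\qquad r\le t\le u.
\end{equation}
For a finite list $F$ of tests and $\eps>0,$ put
\[
\M(F,\eps):=\{P\in\M:\ \Delta_P(t;u,h)\le\eps\ \mbox{ for all }(u,h)\in F\mbox{ and all }t\le u\}.
\]
For $Q\in\Pi(\mu)$ and $\tau\in\T,$ let $F^{Q,\tau}$ be the list obtained from $F$ by replacing each test $(u,h)$ with $u>\tau$ by the test $(\tau,T^Q_{\tau,u}h).$ The other tests are kept.

\begin{lemma}\label{lm:glue}
Let $\M$ be stable, $Q\in\M,$ and $\tau\in\T.$ Suppose that $\Delta_Q(t;u,h)\le\eps$ whenever $(u,h)\in F$ and $\tau<t\le u.$ Then $P\otimes_\tau Q\in\M(F,\eps)$ for every $P\in\M(F^{Q,\tau},\eps).$
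\end{lemma}

\begin{proof}
The law $R:=P\otimes_\tau Q$ belongs to $\M.$ Fix $(u,h)\in F$ and $t\le u.$ There are three cases.

If $u\le\tau,$ then $\Delta_R(t;u,h)=\Delta_P(t;u,h)\le\eps,$ because $R=P$ on $\F_\tau.$

If $t\le\tau<u,$ let $g:=T^Q_{\tau,u}h.$ By \eqref{eq:future}, $\E_R[h(X_u)\,|\,\F_\tau]=g(X_\tau).$ Thus $h(X_u)$ and $g(X_\tau)$ have the same conditional expectations under $R$ given $\F_t$ and given $X_t.$ Hence $\Delta_R(t;u,h)=\Delta_P(t;\tau,g)\le\eps.$

If $\tau<t\le u,$ then $T^R_{t,u}h=T^Q_{t,u}h,$ and $\E_R[h(X_u)\,|\,\F_t]=\E_Q[h(X_u)\,|\,\F_{\tau,t}]$ by \eqref{eq:future}. Since $\F_{\tau,t}\subset\F_t$ and $R=Q$ on $\F^\tau,$ the second expression in \eqref{eq:defect} gives $\Delta_R(t;u,h)\le\Delta_Q(t;u,h)\le\eps.$
\end{proof}

\begin{lemma}\label{lm:nonempty}
If $\M$ is stable and satisfies Assumption~\ref{as:cont}, then $\M(F,\eps)\ne\emptyset$ for every finite list $F$ and every $\eps>0.$
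\end{lemma}

\begin{proof}
Fix $\eps>0$ and $Q\in\M,$ and let $e(F):=\sum_{(u,h)\in F}\|h\|_u^2.$ We prove by induction on $n\ge1$ that $\M(F,\eps)\ne\emptyset$ for all $F$ with $e(F)<n\eps.$ Consider the set
\[
C:=\bigcup_{(u,h)\in F}\big\{t\in\T:\ t\le u,\ \|T^Q_{t,u}h\|_t^2\le\|h\|_u^2-\eps\big\}.
\]
If $C=\emptyset,$ then $Q\in\M(F,\eps)$ by the second inequality in \eqref{eq:two}. This is always the case for $n=1.$

Suppose that $C\ne\emptyset.$ By Lemma~\ref{lm:lsc} and Assumption~\ref{as:cont}(i), $C$ has a largest element $\tau.$ By \eqref{eq:two}, $\Delta_Q(t;u,h)\le\eps$ whenever $(u,h)\in F$ and $\tau<t\le u.$ For some $(u,h)\in F$ with $u\ge\tau$ we have $\|T^Q_{\tau,u}h\|_\tau^2\le\|h\|_u^2-\eps,$ and this inequality forces $u>\tau.$ Passing from $F$ to $F^{Q,\tau}$ does not increase the norm of any test. Therefore $e(F^{Q,\tau})\le e(F)-\eps<(n-1)\eps.$ By the induction hypothesis there is $P\in\M(F^{Q,\tau},\eps),$ and $P\otimes_\tau Q\in\M(F,\eps)$ by Lemma~\ref{lm:glue}.
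\end{proof}

\begin{lemma}\label{lm:dense}
If $\N$ is a minimal stable set satisfying Assumption~\ref{as:cont}, then $\N(F,\eps)$ is dense in $\N$ for every finite list $F$ and every $\eps>0.$
\end{lemma}

\begin{proof}
Let
\[
\N':=\bigcap_{F,\,\eps}\overline{\N(F,\eps)},
\]
where the intersection is over all finite lists of tests and all $\eps>0.$ The sets $\N(F,\eps)$ are nonempty by Lemma~\ref{lm:nonempty}, and they decrease when $F$ grows or $\eps$ decreases. By compactness, $\N'$ is a nonempty closed subset of $\N.$

Let $P,Q\in\N'$ and $\tau\in\T,$ and fix $F$ and $\eps.$ Take any $Q'\in\N(F,\eps).$ By Lemma~\ref{lm:glue},
\[
P'\otimes_\tau Q'\in\N(F,\eps)\qquad\mbox{for all }P'\in\N(F^{Q',\tau},\eps).
\]
The law $P$ belongs to the closure of $\N(F^{Q',\tau},\eps),$ because $P\in\N'.$ Letting $P'\to P$ with $Q'$ fixed, we obtain $P\otimes_\tau Q'\in\overline{\N(F,\eps)}$ from Lemma~\ref{lm:basic}(ii). Next we let $Q'\to Q$ within $\N(F,\eps),$ with $P$ fixed, and obtain $P\otimes_\tau Q\in\overline{\N(F,\eps)}.$ Since $F$ and $\eps$ are arbitrary, $P\otimes_\tau Q\in\N'.$

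Thus $\N'$ is stable, and $\N'=\N$ by minimality.
\end{proof}

The two limits in this proof are taken one after the other, so joint continuity of concatenation is not needed. This is possible because $\N'$ is defined by all Borel tests, including the tests $(\tau,T^{Q'}_{\tau,u}h)$ that depend on $Q'.$

\begin{corollary}\label{cor:opt}
Let $\M$ be a stable set satisfying Assumption~\ref{as:cont}. Let $J:\M\to[0,+\infty]$ be lower semi-continuous and such that
\[
J(P\otimes_\tau Q)+J(Q\otimes_\tau P)\le J(P)+J(Q),\qquad P,Q\in\M,\ \tau\in\T.
\]
Then $J$ attains its minimum at a Markov law.
\end{corollary}

\begin{proof}
The set of minimizers is nonempty and closed. The inequality shows that it is stable, so Theorem~\ref{th:selection} applies to it.
\end{proof}

The inequality in Corollary~\ref{cor:opt} holds with equality for expected costs that are additive in time.

\section{Kellerer's Theorem in Arbitrary Dimension and Corollaries for Diffusions and for Curves of Measures}\label{sec:appl}

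We can now prove the main result of the paper.

\begin{theorem}\label{th:Kellerer}
Let $\T$ be a nonempty totally ordered set, and let $(\mu_t)_{t\in\T}$ be probability measures with finite first moments on $\R^d,$ or on a separable Banach space. The following conditions are equivalent:
\begin{itemize}
\item[{\rm(a)}] $(\mu_t)_{t\in\T}$ is a peacock;
\item[{\rm(b)}] there is a martingale with marginals $(\mu_t)_{t\in\T};$
\item[{\rm(c)}] there is a Markov martingale with marginals $(\mu_t)_{t\in\T}.$
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (c) implies (b), and (b) implies (a) by Jensen's inequality. Assume (a), and let $\nu$ be the normalized peacock from Lemma~\ref{lm:normalize}. By Lemma~\ref{lm:mart} and Theorem~\ref{th:selection}, there is a Markov martingale $(Y_z)_{z\in\T'}$ with marginals $\nu.$ The process $X_t:=Y_{\theta(t)}$ has marginals $\mu_t.$ Since $\theta$ is nondecreasing,
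\[
\sigma(Y_{\theta(t)})\subset\sigma(X_s:s\le t)\subset\sigma(Y_z:z\le\theta(t)).
\]
Therefore $X$ is a martingale and a Markov process in its natural filtration.
\end{proof}

Total ordering of the index set cannot be omitted, even for $d=1$ \cite{Ju}. The next example is a planar variant of the counterexamples in \cite{PRS}. It shows that $\F_t$ cannot be replaced in Theorem~\ref{th:Kellerer} by $\F_{t+}:=\bigcap_{s>t}\F_s,$ even for weakly continuous peacocks.

\begin{example}\label{ex:germ}{\rm
Let $\alpha$ and $\beta$ be continuous nondecreasing functions on $[0,1]$ that vanish exactly at $0.$ Let $\alpha$ be constant on $[2^{-k-1},2^{-k}]$ for even $k,$ and let $\beta$ be constant on this interval for odd $k.$ Let $\mu_t$ assign mass $1/4$ to each of the points $(\pm\alpha(t),0)$ and $(0,\pm\beta(t)).$ This is a peacock on $\R^2$ with $\mu_0=\delta_0.$

Let $X=(X^1,X^2)$ be any martingale with these marginals. If a real martingale has the same distribution at two times, then its values at these times coincide a.s., by the strict form of Jensen's inequality. Hence, for each $k,$ one coordinate of $X$ takes the same value at times $2^{-k-1}$ and $2^{-k}.$ At each positive time exactly one coordinate is nonzero. Therefore the events $A_k:=\{X^1_{2^{-k}}\ne0\}$ coincide a.s. The event $\limsup_kA_k$ belongs to $\F_{0+},$ has probability $1/2,$ and equals $\{X^1_1\ne0\}$ a.s. Since $X_0$ is constant, $X$ is not Markov with respect to $(\F_{t+}).$}
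\end{example}

We turn to diffusions. Let $b:[0,1]\times\R^d\to\R^d$ and $a:[0,1]\times\R^d\to\R^{d\times d}$ be Borel functions, with $a$ symmetric and nonnegative definite, and let
\[
L_tf:=\sum_ib_i(t,\cdot)\,\partial_if+\frac12\sum_{i,j}a_{ij}(t,\cdot)\,\partial_{ij}f.
\]
A probability measure on $C([0,1];\R^d)$ \emph{solves the martingale problem} if $f(X_t)-\int_0^tL_sf(X_s)\,ds$ is an $(\F_t)$-martingale for every $f\in C_c^\infty(\R^d).$

\begin{corollary}[Markov superposition principle]\label{cor:FPK}
Let $(\mu_t)_{t\in[0,1]}$ be a weakly continuous family of probability measures on $\R^d$ such that
\begin{equation}\label{eq:integr}
\int_0^1\!\!\int_{\R^d}\big(|a(t,x)|+|b(t,x)|\big)\,\mu_t(dx)\,dt<\infty
\end{equation}
and $\partial_t\mu_t=L_t^*\mu_t$ in the sense of distributions. Then the martingale problem has a Markov solution with marginals $(\mu_t)_{t\in[0,1]}.$
\end{corollary}

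\begin{proof}
See Appendix~\ref{app}.
\end{proof}

The case $a=0$ gives a Markov process concentrated on the integral curves of $b$ for every such solution of the continuity equation. For another special case, let $dY_t=\beta_t\,dt+\sigma_t\,dW_t$ be an It\^o process with $\E\int_0^1(|\beta_t|+|\sigma_t|^2)\,dt<\infty.$ By It\^o's formula its marginals satisfy the assumptions of Corollary~\ref{cor:FPK} with
\[
b(t,x)=\E[\beta_t\,|\,Y_t=x],\qquad a(t,x)=\E[\sigma_t\sigma_t^\top\,|\,Y_t=x].
\]
Thus the mimicking diffusion of \cite{BS,Gy} can always be chosen to be a Markov process.

Finally, let $(\X,d)$ be a complete separable metric space, let $1<p<\infty,$ and let $W_p$ be the Wasserstein distance of order $p.$ We denote the metric derivative of an absolutely continuous path $X$ by $|\dot X_t|.$

\begin{corollary}\label{cor:Wass}
Let $(\mu_t)_{t\in[0,1]}$ be probability measures on $\X$ such that $W_p(\mu_s,\mu_t)\le\int_s^tv(r)\,dr$ for all $s\le t,$ where $0\le v\in L^p(0,1).$ Then there is a Markov process with marginals $(\mu_t)_{t\in[0,1]}$ and absolutely continuous paths such that
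\[
\E\int_0^1|\dot X_t|^p\,dt\le\int_0^1v(t)^p\,dt.
\]
\end{corollary}

\begin{proof}
See Appendix~\ref{app}.
\end{proof}

If $v$ is the metric derivative of the curve $(\mu_t),$ then every process with absolutely continuous paths and these marginals satisfies the opposite inequality \cite{Li}. So the minimal action is attained by a Markov process. The Markov laws constructed in this paper need not be unique, and the use of Zorn's lemma does not provide a formula for them.

\appendix

\section{Proofs of Lemmas~\ref{lm:mart}, \ref{lm:normalize}, Theorem~\ref{th:selection}, and Corollaries~\ref{cor:FPK}, \ref{cor:Wass}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lm:mart}]
A law $P\in\Pi(\mu)$ belongs to ${\rm Mart}(\mu)$ if and only if
\begin{equation}\label{eq:martcond}
\E_P\big[\xi\,(\ell_k(X_u)-\ell_k(X_t))\big]=0
\end{equation}
for all $k,$ all $t\le u,$ and all product variables $\xi$ involving only times up to $t.$ Truncating $\ell_k$ changes the left-hand side by an amount that tends to zero uniformly over $\Pi(\mu).$ Hence each condition \eqref{eq:martcond} defines a closed set, by Lemma~\ref{lm:basic}(i).

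Any finitely many of these conditions involve only some times $t_1<\dots<t_n$ and the functionals $\ell:=(\ell_1,\ldots,\ell_m)$ for some $m.$ The images of $\mu_{t_1},\ldots,\mu_{t_n}$ under $\ell$ increase in the convex order on $\R^m.$ By Strassen's theorem \cite[Theorem~8]{St}, they are the marginals of a martingale $(Z_1,\ldots,Z_n).$ Given this martingale, draw $X_{t_1},\ldots,X_{t_n}$ independently, with $X_{t_i}$ distributed according to $\mu_{t_i}$ conditioned on $\ell(x)=Z_i.$ Draw all other coordinates independently with distributions $\mu_t.$ Then $\ell(X_{t_i})=Z_i,$ and for $i\le j,$
\[
\E[Z_j\,|\,X_{t_1},\ldots,X_{t_i}]=\E[Z_j\,|\,Z_1,\ldots,Z_i]=Z_i.
\]
The resulting law satisfies the chosen conditions. By compactness of $\Pi(\mu),$ the closed set ${\rm Mart}(\mu)$ is nonempty.

Let $P,Q\in{\rm Mart}(\mu)$ and $R=P\otimes_\tau Q.$ The identity $\E_R[X_u\,|\,\F_t]=X_t$ holds for $t\le u\le\tau$ because $R=P$ on $\F_\tau.$ It holds for $\tau\le t\le u$ by \eqref{eq:future}, and for $t<\tau<u$ by the tower property. Thus ${\rm Mart}(\mu)$ is stable.

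To prove \eqref{eq:modulus}, let $\psi(y):=\sqrt{1+y^2}$ and $B(y,z):=\psi(z)-\psi(y)-\psi'(y)(z-y).$ Since $\psi(y)^2\psi(z)^2-(1+yz)^2=(z-y)^2,$
\[
B(y,z)=\frac{\psi(y)\psi(z)-1-yz}{\psi(y)}\ge\frac{(z-y)^2}{2\psi(y)^2\psi(z)}.
\]
Consequently,
\[
\min\{1,|z-y|\}\le|z-y|^{1/2}\le(2B(y,z))^{1/4}\,\psi(y)^{1/2}\,\psi(z)^{1/4}.
\]
The martingale property gives $\sum_k2^{-k}\,\E_PB(\ell_k(X_s),\ell_k(X_t))=\theta(t)-\theta(s).$ We apply H\"older's inequality with exponents $4,2,4$ to the product of $P$ and the weights $2^{-k}.$ It gives
\[
\E_P\,\rho(X_s,X_t)\le\big(2(\theta(t)-\theta(s))\big)^{1/4}\theta(s)^{1/2}\theta(t)^{1/4},
\]
and \eqref{eq:modulus} follows because $\theta(s)\le\theta(t).$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:normalize}]
The function $\theta$ is nondecreasing. By Lemma~\ref{lm:mart}, $\theta(s)=\theta(t)$ implies $\mu_s=\mu_t.$ Hence $\nu_{\theta(t)}:=\mu_t$ defines a peacock indexed by $S:=\theta(\T),$ and $\int\varphi\,d\nu_s=s$ for $s\in S.$ By Lemma~\ref{lm:mart}, it is the family of marginals of a martingale $(Y_s,\G_s)_{s\in S}.$

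Let $\T'$ be the intersection of the closure of $S$ with the convex hull of $S.$ This set satisfies Assumption~\ref{as:cont}(i). A point $z\in\T'\setminus S$ is a limit of points of $S$ from at least one side. If it is a limit from the right, set $\G_z:=\bigcap_{s\in S,\,s>z}\G_s.$ Otherwise set $\G_z:=\bigvee_{s\in S,\,s<z}\G_s.$ Then $(\G_z)_{z\in\T'}$ is a filtration. Define $Y_z:=\E[Y_u\,|\,\G_z],$ where $u\in S$ and $u\ge z.$ This does not depend on the choice of $u,$ and $(Y_z)_{z\in\T'}$ is a martingale. Let $\nu_z$ be the distribution of $Y_z.$ Then $(\nu_z)_{z\in\T'}$ is a peacock.

For $z\in\T'\setminus S,$ take a monotone sequence $s_n\to z$ in $S$ from the side used to define $\G_z.$ Then $\E\|Y_{s_n}-Y_z\|\to0$ by the convergence theorem for conditional expectations along a monotone sequence of $\sigma$-fields. That theorem extends from the real case to $\BB$ by approximating $Y_u$ with simple functions. Since $\varphi$ is Lipschitz, $\int\varphi\,d\nu_z=\lim_ns_n=z.$
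\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:selection}]
By compactness, the intersection of a chain of stable subsets of $\M$ is nonempty, and hence it is stable. By Zorn's lemma, $\M$ has a minimal stable subset. Let $\N$ be any such subset. We shall find a Markov law in $\N.$ Let $G\subset\N$ be the dense $G_\delta$ set given by Theorem~\ref{th:generic} applied to $\N.$

\emph{Step 1: the Markov property at times in $D$.} We claim that
\begin{equation}\label{eq:step1}
\Delta_P(r;u,h)=0\qquad\mbox{for all }P\in G,\ h\in\HH,\mbox{ and }r\le u\mbox{ in }D.
\end{equation}
By Lemma~\ref{lm:dense}, there are $P_n\in\N(\{(u,h)\},1/n)$ with $P_n\to P.$ Let $\xi$ be a product variable involving only times up to $r,$ with $|\xi|\le1.$ By the Cauchy--Schwarz inequality,
\[
\Big|\E_{P_n}\big[\xi\big(h(X_u)-T^P_{r,u}h(X_r)\big)\big]\Big|\le n^{-1/2}+\|T^{P_n}_{r,u}h-T^P_{r,u}h\|_r.
\]
The right-hand side tends to zero by \eqref{eq:strong}. By Lemma~\ref{lm:basic}(i), the expectation on the left converges to the same expectation under $P.$ Hence $\E_P[\xi(h(X_u)-T^P_{r,u}h(X_r))]=0$ for all such $\xi,$ and \eqref{eq:step1} follows.

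\emph{Step 2: a bound at all intermediate times.} Fix $h\in\HH$ and $r\le u$ in $D.$ For $P\in\N$ put
\[
\gamma(P):=\|T^P_{r,u}h\|_r^2,\qquad m(P):=\min_{t\in\T\cap[r,u]}\|T^P_{t,u}h\|_t^2.
\]
By Lemma~\ref{lm:lsc} and compactness of $\T\cap[r,u],$ the minimum is attained and $m$ is lower semi-continuous on $\N.$ By \eqref{eq:strong}, the function $\gamma$ on $\N$ is continuous at each point of $G.$ Therefore, for each $\eps>0,$ the set
\[
O:=\{P\in G:\ m(P)>\gamma(P)-3\eps\}
\]
is open in $G.$

We show that $O$ is dense. Let $U\subset\N$ be a nonempty open set, and choose $P_0\in U\cap G.$ After shrinking $U$ around $P_0,$ we have $|\gamma-\gamma(P_0)|<\eps$ on $U.$ By Lemma~\ref{lm:dense}, there is $Q\in U\cap\N(\{(u,h)\},\eps).$ The first inequality in \eqref{eq:two} gives
\[
m(Q)\ge\gamma(Q)-\eps>\gamma(P_0)-2\eps.
\]
Thus the open set $\{P\in U:m(P)>\gamma(P_0)-2\eps\}$ is nonempty, and it contains a point $P$ of $G.$ This point belongs to $O,$ because $\gamma(P)<\gamma(P_0)+\eps.$

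A $G_\delta$ subset of a compact metric space is a Baire space. Hence the countably many sets $O$ corresponding to $h\in\HH,$ $r\le u$ in $D,$ and $\eps=1,1/2,1/3,\ldots$ have a common point $P.$ For this law,
\begin{equation}\label{eq:step2}
\|T^P_{t,u}h\|_t^2\ge\|T^P_{r,u}h\|_r^2\qquad\mbox{for all }h\in\HH,\ r,u\in D,\mbox{ and }t\in\T\cap[r,u].
\end{equation}

\emph{Step 3: the Markov property at all times.} Let $P$ be the law from Step~2. Fix $h\in\HH,$ $u\in D,$ and $t\le u.$ If $t\in D,$ then $\Delta_P(t;u,h)=0$ by \eqref{eq:step1}. If $t\notin D,$ then, by the choice of $D,$ there are $r_n\in D$ strictly increasing to $t.$ Since $X_{r_n}\to X_t$ in probability, the $\sigma$-fields $\F_t$ and $\bigvee_n\F_{r_n}$ coincide up to $P$-null sets. The martingale convergence theorem, \eqref{eq:step1}, and \eqref{eq:step2} give
\[
\begin{aligned}
\E_P\Big[\big(\E_P[h(X_u)\,|\,\F_t]\big)^2\Big]&=\lim_{n\to\infty}\E_P\Big[\big(\E_P[h(X_u)\,|\,\F_{r_n}]\big)^2\Big]\\
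&=\lim_{n\to\infty}\|T^P_{r_n,u}h\|_{r_n}^2\le\|T^P_{t,u}h\|_t^2.
\end{aligned}
\]
By \eqref{eq:defect}, again $\Delta_P(t;u,h)=0.$

Now let $t<u$ be arbitrary points of $\T.$ Choose $u_n\in D$ with $u_n>t$ and $u_n\to u.$ For $h\in\HH$ we have $h(X_{u_n})\to h(X_u)$ in $L^2(P),$ so $\Delta_P(t;u,h)=0.$ Since $\HH$ is countable and separates probability measures, the regular conditional distributions of $X_u$ given $\F_t$ and given $X_t$ coincide a.s. Thus $P$ is Markov.

Finally, a law $P$ is Markov if and only if $P\otimes_\tau P=P$ for all $\tau,$ that is, if and only if $\{P\}$ is stable. By minimality, $\N=\{P\}.$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FPK}]
Let $\mathcal L$ be the set of solutions of the martingale problem with marginals $(\mu_t).$ The superposition principle \cite[Theorem~2.5]{Tr} states that $\mathcal L\ne\emptyset$ under the assumptions of the corollary.

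We first show that $\mathcal L$ is weakly compact as a set of measures on $C([0,1];\R^d).$ Under $P\in\mathcal L,$
\[
X_t=X_0+\int_0^tb(s,X_s)\,ds+M_t,
\]
where $M$ is a continuous local martingale with $\langle M\rangle_t=\int_0^ta(s,X_s)\,ds.$ Let $g:=|a|+|b|.$ For each $K>0,$ the increments of the drift and of $\langle M\rangle$ over all intervals of length at most $\delta$ are bounded by
\[
K\delta+\int_0^1(g\mathbf 1_{\{g>K\}})(s,X_s)\,ds.
\]
The expectation of the last integral is the same for all $P\in\mathcal L,$ and it tends to zero as $K\to\infty$ by \eqref{eq:integr}. Hence the distributions of the drift and of $\langle M\rangle$ are tight. Each coordinate of $M$ is a Brownian motion time-changed by its quadratic variation, so the distributions of $M$ are tight as well. Thus $\mathcal L$ is tight.

For $f\in C_c^\infty(\R^d),$ the function $(s,x)\mapsto L_sf(x)$ can be approximated in $L^1(\mu_s(dx)\,ds)$ by bounded continuous functions. The resulting error in the martingale identity is small uniformly over all measures with marginals $(\mu_t).$ Therefore this identity, tested against bounded continuous functions of the past, passes to weak limits. Hence $\mathcal L$ is closed.

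Let $\M\subset\Pi(\mu)$ be the set of the corresponding laws on $(\R^d)^{[0,1]},$ with $\rho(x,y):=\min\{1,|x-y|\}.$ It is compact as a continuous image of $\mathcal L,$ and tightness of $\mathcal L$ gives Assumption~\ref{as:cont}. For $P,Q\in\mathcal L,$ formula \eqref{eq:concat} defines a measure on continuous paths, because the two pieces agree at time $\tau.$ It satisfies the martingale identity on $[0,\tau].$ On $[\tau,1]$ the increments of $f(X_t)-\int_0^tL_sf(X_s)\,ds$ are $\F^\tau$-measurable, so the identity holds there by \eqref{eq:future}. Thus $\M$ is stable, and Theorem~\ref{th:selection} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Wass}]
Let $\rho:=\min\{1,d\},$ and let $\M$ be the set of all $P\in\Pi(\mu)$ such that
\begin{equation}\label{eq:Lp}
\big(\E_P\,d(X_s,X_t)^p\big)^{1/p}\le\int_s^tv(r)\,dr,\qquad 0\le s\le t\le1.
\end{equation}
For fixed $s$ and $t,$ condition \eqref{eq:Lp} is closed, because its left-hand side is lower semi-continuous in $P.$ Given finitely many times, we can glue optimal couplings of consecutive marginals. By Minkowski's inequality, the resulting law satisfies \eqref{eq:Lp} for all pairs of these times. Hence $\M\ne\emptyset$ by compactness. Minkowski's inequality also shows that $\M$ is closed under concatenation, and \eqref{eq:Lp} implies Assumption~\ref{as:cont}. By Theorem~\ref{th:selection}, $\M$ contains a Markov law $P.$

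It remains to choose a modification with absolutely continuous paths. For $n\ge1,$ let
\[
g_n(t):=2^nd\big(X_{k2^{-n}},X_{(k+1)2^{-n}}\big),\qquad t\in[k2^{-n},(k+1)2^{-n}),
\]
and let $A:=\liminf_n\int_0^1g_n^p\,dt.$ By \eqref{eq:Lp}, Jensen's inequality, and Fatou's lemma, $\E_PA\le\int_0^1v^p\,dt.$ For each path with $A<\infty,$ a subsequence of $(g_n)$ converges weakly in $L^p(0,1)$ to a function $g$ with $\int_0^1g^p\,dt\le A.$ The triangle inequality gives $d(X_s,X_t)\le\int_s^tg\,dr$ for all dyadic $s\le t.$ Since $\X$ is complete, the path restricted to the dyadic times extends to an absolutely continuous path $\tilde X$ with $|\dot{\tilde X}|\le g$ a.e. By continuity in probability, $\tilde X$ is a modification of $X.$ It has the same finite-dimensional distributions, so it is Markov, and it satisfies the required bound.
\end{proof}

\end{document}
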